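\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{euscript}
\usepackage{enumerate}
\usepackage[matrix,arrow]{xy}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\dfn}{\textbf}
\newcommand{\cC}{{\EuScript C}}
\newcommand{\cE}{{\EuScript E}}
\newcommand{\cG}{{\EuScript G}}
\newcommand{\cH}{{\EuScript H}}
\newcommand{\cO}{{\EuScript O}}
\newcommand{\cP}{{\EuScript P}}
\newcommand{\cR}{{\EuScript R}}
\newcommand{\cS}{{\EuScript S}}
\newcommand{\A}{\mathbb A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Sm}{Sm}
\newcommand{\Sh}{Sh}
\newcommand{\map}{\rightarrow}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
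\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Ho}{Ho}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Spec}{Spec}

\numberwithin{equation}{subsection}

\begin{document}

\title{Rigidity of the unstable motivic homotopy category}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Motivic homotopy theory starts with two choices: a base scheme and a model
category. We show that both can be recovered from the unstable homotopy
category, regarded as a category with no further structure. It determines
any reduced, quasi-compact and quasi-separated base. When the base is
integral, normal and Noetherian, it also determines the
$\infty$-category of motivic spaces, and its only self-equivalences are the
automorphisms of the base. One ingredient is a motivic Kan--Thurston theorem,
in which sheaves of sets take the place of aspherical spaces.
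\end{abstract}

\maketitle

\section{Introduction}

There are many model categories of motivic spaces. One can use sheaves or
presheaves, and the cofibrations can be projective, injective or, following
Isaksen \cite{I}, flasque. Each time a new model appears, someone has to
compare it with the old ones. This raises two questions. Could a model have
the right homotopy category and still describe a different homotopy theory?
And could two comparisons between the same models disagree? The purpose of
this paper is to answer both.

Write $\cH(S)$ for the $\infty$-category of motivic spaces over a scheme $S$,
and $\Ho(S)$ for its homotopy category, which is the category of Morel and
Voevodsky \cite{MV}. Suppose that $S$ is integral, normal and Noetherian; for
example, it could be the spectrum of any field or of $\Z$.
Theorem \ref{thm:rigid} says that if $\cC$ is any complete and cocomplete
$\infty$-category, then \emph{every equivalence from $\Ho(S)$ to the homotopy
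category of $\cC$ lifts to an equivalence $\cH(S) \map \cC$}. The given
equivalence is not assumed to respect suspensions, homotopy pushouts or mapping
spaces. In particular, when $S$ has finite dimension, a combinatorial model
category with homotopy category $\Ho(S)$ is Quillen equivalent to the motivic
flasque model category.

The second question is about self-equivalences, and its answer is a
reconstruction theorem. For reduced, quasi-compact and quasi-separated schemes
$S$ and $T$, Theorem \ref{thm:base} says that \emph{the space of equivalences
$\cH(S) \map \cH(T)$ is the discrete set of isomorphisms $T \map S$}. It also
says that $S$ and $T$ are isomorphic as soon as $\Ho(S)$ and $\Ho(T)$ are
equivalent. So contracting the affine line loses no information about a
reduced base, not even its addition. Over $\Z$, a prime field or the real
numbers, the space of comparisons between any two models is contractible.

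Both proofs rely on the motivic spaces that are just sheaves of sets, such as
$\Gm$. There are more of these than one might expect. Every smooth scheme over
a reduced base is covered by them, and this allows us to rebuild the Nisnevich
topos from $\Ho(S)$. Over an integral normal Noetherian base,
Theorem \ref{thm:KT} says that \emph{every motivic space receives a map from an
$\A^1$-invariant sheaf of sets that becomes an equivalence after one simplicial
suspension}. Nothing like this is true of ordinary sets and spaces. The
motivic statement comes from the geometry behind the Steinberg relation.

All our results concern the unpointed, unstable category. The stable category
does not determine a reduced base (see Remark \ref{rem:sharp}). We do not know
whether normality is needed in Theorems \ref{thm:KT} and \ref{thm:rigid}.

\subsection{Related work}

The prototype for Theorem \ref{thm:rigid} is Schwede's theorem \cite{S} that the
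stable homotopy category, with its triangulation, has a unique model. The
self-equivalences of the homotopy theories of higher categories were computed in
\cite{To} and \cite{BSP}. We are not aware of published results of either kind for
motivic spaces. Note that $\cH(S)$ is not in general an $\infty$-topos; see
\cite{RS}.

Schemes have been reconstructed from their quasi-coherent sheaves by Gabriel
and Rosenberg (see \cite{Br}), from categories of schemes over them \cite{Mo}
\cite{vD} \cite{Y}, and, under arithmetic hypotheses, from their small \'etale
topoi \cite{V} \cite{CHW}. Of these, \cite{vD} and \cite{Y} are closest to
Theorem \ref{thm:topos}. Our site contains only smooth schemes, so it usually
does not contain the closed points of the base. We find the structure sheaf among
the endomorphisms of a germ, an idea borrowed from Lawvere's synthetic
differential geometry (see \cite{K}). Definition \ref{defn:hausdorff} is modeled
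on separation for the double negation topology of a topos.

Theorem \ref{thm:KT} is an analogue of the theorem of Kan and Thurston \cite{KT}.
As in \cite{Ma}, we replace simplices by acyclic objects one dimension at a time.
Lemma \ref{lem:interval} is a variant of the unstable Steinberg relation, which
goes back to Hu and Kriz \cite{HK}. See \cite{H3} for a corrected proof, following
an objection of Druzhinin, and \cite{P} for an approach by Zariski excision.
Lemma \ref{lem:discrete} uses the principle that algebraic identities can force
homotopy groups to vanish \cite{Ta}, and Corollary \ref{cor:closed} detects
equivalences with large wedges of circles as in \cite{MMS}.

\section{Motivic spaces}

Base schemes are always quasi-compact and quasi-separated. We use
$\infty$-categories as in \cite{L} and assume that they are locally small.
Brackets $[-,-]$ denote homotopy classes of maps.

Let $\Sm_S$ be the category of smooth $S$-schemes of finite presentation.
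Let $\Sh(S)$ be the $\infty$-category of Nisnevich sheaves of spaces on $\Sm_S$.
These are the presheaves that take the empty scheme to a point and elementary
Nisnevich squares to pullback squares. It contains the ordinary topos $\cE(S)$ of
sheaves of sets, and it contains the $\infty$-category $\cH(S)$ of
$\A^1$-invariant sheaves. For $S$ Noetherian of finite dimension, $\cH(S)$
underlies the motivic model structures of \cite{MV} and \cite[\S~5]{I}. The
localization $L: \Sh(S) \map \cH(S)$ preserves finite products, and every slice
of $\cH(S)$ is cartesian closed \cite[Prop.~3.15]{H2}.

\begin{defn}
An object of $\Sm_S$ is \dfn{toral} if it is separated over $S$ and has an
\'etale $S$-map to $\Gm^n$ for some $n \geq 0$. The full subcategory of toral
schemes is $\cR(S)$.
\end{defn}

Finite products of toral schemes are toral. So is any object of $\Sm_S$ that is
separated and \'etale over a toral scheme. We give $\cR(S)$ the Nisnevich
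topology.

\begin{lemma}
\label{lem:toral}
\mbox{}
\begin{enumerate}[(a)]
\item Restriction identifies $\Sh(S)$ with the $\infty$-category of sheaves on
$\cR(S)$.
\item If $S$ is reduced, then toral schemes belong to $\cH(S)$.
\item A subobject of an $\A^1$-invariant sheaf is $\A^1$-invariant. For any sheaf
$F$, the map $F \map LF$ is locally surjective on $\pi_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
A smooth scheme is locally \'etale over $\A^n$, and $\A^1$ is the union of two
copies of $\Gm$. Hence each object of $\Sm_S$ has a finite open cover by toral
schemes, and all intersections of its members are toral. Any Nisnevich cover of a
toral scheme is refined by one consisting of affine, hence toral, schemes.
Part (a) now follows from the comparison lemma \cite[Lem.~C.3]{H1}.

For (b), let $X$ be toral and let $u: \A^1 \times U \map X$ be a map in $\Sm_S$.
Since $U$ is reduced, $u(t,x)$ and $u(0,x)$ have the same composite to $\Gm^n$.
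Their equalizer is therefore open and closed. It contains the zero section, so it
is everything.

The first claim of (c) follows by restricting along the zero section and the
projection. It shows that the image of $F$ in $LF$ is $\A^1$-invariant. By the
universal property of $LF$, the identity of $LF$ factors through this image.
\end{proof}

Thus $\cH(S)$ is a localization of the $\infty$-category of presheaves on
$\cR(S)$. Consequently, restriction to $\cR(S)$ is fully faithful on
colimit-preserving functors out of $\cH(S)$.

\section{The Nisnevich topos}

The schemes in this section need not be reduced. Let $\cO$ be the sheaf of rings
represented by $\A^1$.

We start by describing the points of $\cE(S)$. Let $\cP$ be the category of
henselian local $S$-schemes that are cofiltered limits of affine objects of
$\Sm_S$, with all $S$-maps as morphisms. Each $P$ in $\cP$ has a stalk functor
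$F(P) = \colim_{P \map U} F(U)$, and these functors detect isomorphisms.
Every point of the topos arises in this way. Indeed, points correspond to
pro-objects $P$ of the site of affine objects such that each map $P \map U$ lifts
to each cover of $U$ \cite[IV.6.8]{SGA4}. Zariski covers force the limit to be
local. If $a + t g(t)$ is a polynomial over $U$ with $g(0)$ invertible, then $U$ is
covered by $U[1/a]$ and by the scheme of simple roots at which $g$ is invertible.
Lifting to these covers is Hensel's lemma. The upshot is that $\cP$ and its stalk
functors depend only on the abstract category $\cE(S)$.

\begin{thm}
\label{thm:topos}
Every equivalence of categories $\cE(S) \map \cE(T)$ is isomorphic to $f^*$ for a
unique isomorphism $f: T \map S$. The isomorphism of functors is also unique.
\end{thm}

\begin{proof}
Use the equivalence to identify the two topoi, and write $\cO'$ for the structure
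sheaf coming from $T$. The main point, proved below in
Proposition \ref{prop:ring}, is that $\cO$ and $\cO'$ are isomorphic sheaves of
rings.

There is only one such isomorphism. For an automorphism of the ring $\cO$ is given
locally on $S$ by a polynomial $p$ with $p'(0)$ invertible and $p(xy) = p(x)p(y)$.
Comparing coefficients of $y$ gives $p(x) = x$.

Next we recognize the open subsets of $S$ among the subsheaves $V$ of the terminal
sheaf. They are exactly those with the following property: if $Q \map P$ is a map
in $\cP$ such that $\cO(P) \map \cO(Q)$ is local and $V(Q)$ is non-empty, then
$V(P)$ is non-empty. Open subsets clearly have this property. Conversely, let $W$
be the union of the images in $S$ of all $U$ with $V(U)$ non-empty. It is open and
contains $V$. The property, applied to the maps of henselizations
$U^h_u \map S^h_s$, shows that $V(S^h_s)$ is non-empty for all $s$ in $W$. Every
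object of $\cP$ over $W$ maps to some such $S^h_s$, so $V = W$.

Now $S$ and $T$ have isomorphic lattices of open sets, so they are homeomorphic.
The ring of functions on $W$ is $\Hom(W,\cO)$, so we get an isomorphism of schemes
$f: T \map S$. Use it to identify $T$ with $S$. Our equivalence becomes a
self-equivalence $\Psi$ that fixes the open subsets of $S$, together with an
isomorphism $\Psi\cO \cong \cO$ of $\cO_S$-algebras. Let $X$ be an affine object of
$\Sm_S$ lying over an affine open set $W$. The map
$\Hom(X,\cO) \map \Hom(\Psi X, \cO)$ defines a natural map $\Psi X \map X$. This
is an isomorphism because $X$ is cut out of $W \times \cO^n$ by finitely many
polynomial equations and $\Psi$ preserves limits. Such objects $X$ generate the
topos, so $\Psi$ is isomorphic to the identity.

The construction of $f$ depends only on the isomorphism class of the equivalence,
and it recovers $f$ from $f^*$. So $f$ is unique. Finally, an automorphism of the
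identity functor acts on $\cO$ as a ring automorphism. It is therefore trivial on
$\cO$, hence on affine schemes, hence everywhere.
\end{proof}

It remains to find the structure sheaf inside the topos. We do this first at a
single point $P = \Spec A$.

Let $\cG(P)$ be the category of diagrams $P \map Q \map P$ in $\cP$ whose composite
is the identity. It has $P$ as a zero object. Let $D^n = D^n_P$ be the
henselization of $\A^n_P$ at the closed point of the zero section, and put
$D = D^1$. A map $Q \map D^n$ in $\cG(P)$ is the same thing as $n$ elements of
$\cO(Q)$ that vanish on $P$. In particular, $D^n$ is the $n$-fold product of $D$.
An endomorphism of $D^n$ whose Jacobian along $P$ is invertible is an
automorphism, since it comes from a map that is \'etale along the zero section.

From now on we identify $\cE(S)$ with $\cE(T)$, and primes denote objects defined
using $T$. The category $\cG(P)$ is the same for both.

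\begin{lemma}
\label{lem:germ}
The objects $D$ and $D'$ of $\cG(P)$ are isomorphic.
\end{lemma}

\begin{proof}
First we show that a retract of $D^n$ is isomorphic to some $D^m$. Let $e$ be the
idempotent. Since $A$ is local, we can choose linear coordinates $t_i$ in which the
Jacobian of $e$ is the projection onto the first $m$ coordinates. Take $e^*t_i$ for
$i \leq m$ and $t_i - e^*t_i$ for $i > m$ as new coordinates. In these
coordinates, $e$ itself is that projection.

Now regard $D$ as a point of $\cE(T)$. The coordinate $t$ lies in the stalk
$\cO(D)$, so it is pulled back from a section of the sheaf $\cO$ along a map
$D \map Y$ with $Y$ in $\Sm_T$. This map factors through the henselization of
$Y \times_T P$ along the induced section, which is some $(D')^n$. So $t$ is pulled
back from an element of $\cO((D')^n)$ that vanishes on $P$. In other words, $D$ is
a retract of $(D')^n$, and hence $D \cong (D')^m$. By symmetry,
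$D' \cong D^{m'}$. Thus $D \cong D^{mm'}$, and the ranks of the conormal modules
show that $mm' = 1$.
\end{proof}

\begin{lemma}
\label{lem:stalk}
There is a ring isomorphism $\lambda_P: \cO(P) \map \cO'(P)$ with the following
property. Let $\theta$ in $\cO'(D)$ be any element that defines an isomorphism
$D \map D'$. Then $\lambda_P(a) = b$ if and only if
\begin{equation}
\label{eq:tangent}
\theta(at) - b\,\theta(t) = g(t,t)
\end{equation}
for some $g$ in $\cO'(D^2)$ that vanishes on both axes.
\end{lemma}

\begin{proof}
Identify $D'$ with $D$ using $\theta$. Taking derivatives along $P$ gives two
surjective maps of monoids, $\delta: \End(D) \map \cO(P)$ and
$\delta': \End(D) \map \cO'(P)$. The second does not depend on $\theta$ because
$\cO'(P)$ is commutative.

Let $\Delta, i_1, i_2: D \map D^2$ be the diagonal and the two axes. For any
$g: D^2 \map D$, we have
\[
\delta(g\Delta) = \delta(g i_1) + \delta(g i_2).
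\]
Moreover, $\delta(e) = 0$ if and only if $e = g\Delta$ for some $g$ with
$g i_1 = g i_2 = 0$. Indeed, if $e = t^2 h(t)$, we can take $g = t_1 t_2 h(t_1)$.
Both statements also hold for $\delta'$. The second shows that $\delta$ and
$\delta'$ vanish on the same elements.

Suppose that $\delta(e_1) = \delta(e_2)$. Using the addition of $\cO$, put
$g = e_1(t_1) + e_2(t_2) - e_1(t_2)$. Then $g\Delta = e_2$, $g i_1 = e_1$, and
$\delta(g i_2) = 0$. It follows that $\delta'(e_1) = \delta'(e_2)$. By symmetry,
$\delta' = \lambda_P \delta$ for a multiplicative bijection $\lambda_P$. The maps
$g = a_1t_1 + a_2t_2$ show that $\lambda_P$ is additive. Finally, the left side of
\eqref{eq:tangent} is an endomorphism whose image under $\delta'$ is
$\lambda_P(a) - b$.
\end{proof}

\begin{prop}
\label{prop:ring}
The maps $\lambda_P$ are the stalks of an isomorphism $\cO \map \cO'$.
\end{prop}

\begin{proof}
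For $U$ in $\Sm_S$, consider the pairs $(a,b)$ in $\cO(U) \times \cO'(U)$ such that
$\lambda_P(a) = b$ for all $P \map U$. They form a subsheaf of $\cO \times \cO'$,
and it suffices to show that its stalk at $P$ is the whole graph of $\lambda_P$.
So suppose that $\lambda_P(a) = b$ for one map $P \map U$. We must shrink $U$,
meaning that we replace it by $U_1$ for some factorization
$P \map U_1 \map U$, so that $\lambda_Q(a) = b$ for every point $Q \map U$.

By a neighborhood in $\A^n_U$, we mean an \'etale map $E \map \A^n_U$ with a lift of
the zero section. The scheme $D^n_P$ is the limit of all neighborhoods as $U$
shrinks. So finitely many sections of sheaves over the $D^n_P$, and finitely many
equations between them, descend to neighborhoods. For any point $Q \map U$, the
scheme $D^n_Q$ lifts uniquely to each neighborhood, compatibly with the zero
sections. Applying this to $\theta$ and $g$, we obtain maps
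$\theta_Q: D_Q \map D'_Q$ and elements $g_Q$ that vanish on the axes and satisfy
\eqref{eq:tangent}. We only have to arrange that every $\theta_Q$ is an
isomorphism.

The inverse of $\theta$ descends to an element $\eta$ of $\cO(E')$ that vanishes on
the zero section. Here $E'$ is a neighborhood in $\A^1_{U'}$, for some map
$P \map U'$ with $U'$ in $\Sm_T$. View $U'$ and $E'$ as sheaves on $\Sm_S$. After
shrinking $U$, the map $P \map U'$ descends to $w: U \map U'$, and the composite
$D_P \map D'_P \map E'$ descends to $\psi: E \map E'$ for a neighborhood $E$ in
$\A^1_U$. We may assume that $\psi$ preserves zero sections, that its projection to
$U' \times \cO'$ is $(w,\theta)$, and that $\eta\psi = t$.

For any $Q \map U$, the restriction of $\psi$ to $D_Q$ is then the composite of
$\theta_Q$ with $D'_Q \map E'$, by uniqueness of lifts along the \'etale map
$E' \map \A^1_{U'}$. So $\eta$ provides a left inverse to $\theta_Q$. By
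Lemma \ref{lem:germ}, we can view $\theta_Q$ as an endomorphism of $D_Q$. Its
derivative is a unit, so it is an isomorphism.
\end{proof}

\section{Recovering the base scheme}

Throughout this section, $S$ and $T$ are reduced. The following notion makes sense
in any category with an initial object, so it is preserved by equivalences.

\begin{defn}
\label{defn:hausdorff}
Two maps $A \map X$ in $\Ho(S)$ \dfn{agree densely} if for every map $A' \map A$
with $A'$ not initial, there is a map $A'' \map A'$ with $A''$ not initial such
that the two composites $A'' \map X$ are equal. An object $X$ is \dfn{Hausdorff}
if any two maps into $X$ that agree densely are equal.
\end{defn}

\begin{thm}
\label{thm:base}
Let $S$ and $T$ be reduced, quasi-compact and quasi-separated.
\begin{enumerate}[(a)]
\item For every equivalence of categories $\Phi: \Ho(S) \map \Ho(T)$, there is a
unique isomorphism $f: T \map S$ such that $\Phi$ and $f^*$ have isomorphic
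restrictions to $\cR(S)$. The isomorphism between the restrictions is unique.
\item The map $f \mapsto f^*$ is a homotopy equivalence from the set of isomorphisms
$T \map S$ to the space of equivalences $\cH(S) \map \cH(T)$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\cS$ be the category of Hausdorff objects of $\Ho(S)$. By
Lemma \ref{lem:hausdorff} below, it is a full subcategory of $\cE(S)$ that contains
the generators $\cR(S)$ and is closed under subobjects. Therefore its
monomorphisms are monomorphisms of sheaves. Moreover, a family of maps
$X_i \map X$ in $\cS$ is jointly epimorphic in $\cE(S)$ if and only if it does not
factor through a proper subobject of $X$ in $\cS$. Call such families covers. We
have shown that $\Phi$ and its inverse preserve them.

Let $\cS_0$ consist of the objects of $\cS$ for which every cover has a finite
subcover. It contains $\cR(S)$. It is essentially small, since its objects are
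quotients of finite coproducts of toral schemes. A topos is the category of sheaves
on any small generating full subcategory, with the jointly epimorphic families as
covers \cite[IV.1.2.1]{SGA4}. So the restriction of $\Phi$ to $\cS_0$ extends to an
equivalence $\cE(S) \map \cE(T)$. Isomorphisms between such equivalences correspond
to isomorphisms between their restrictions to $\cR(S)$. Part (a) now follows from
Theorem \ref{thm:topos}.

For (b), recall that restriction to $\cR(S)$ is fully faithful on equivalences
$\cH(S) \map \cH(T)$. The restricted functors take values in the ordinary category
of $0$-truncated objects, so the space of isomorphisms between two of them is a
set that can be computed in $\Ho(T)$. Thus (b) follows from (a).
\end{proof}

\begin{lemma}
\label{lem:hausdorff}
Every Hausdorff object is a sheaf of sets, and its subsheaves are Hausdorff. Every
toral scheme is Hausdorff.
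\end{lemma}

\begin{proof}
Observe that an object fails to be initial exactly when it receives a map from a
non-empty toral scheme.

Let $X$ be Hausdorff, let $U$ be toral, and let $\alpha$ belong to
$\pi_n(X(U),x)$ with $n \geq 1$. Then $\alpha$ and the trivial class give two maps
$L(U \times S^n) \map X$ that agree on $U$. The map $U \map L(U \times S^n)$ is
locally surjective by Lemma \ref{lem:toral}(c), so the two maps agree densely.
Hence $\alpha$ is freely null-homotopic, and so it is trivial. This shows that $X$
is a sheaf of sets. A subsheaf of $X$ is $\A^1$-invariant and its inclusion is a
monomorphism in $\Ho(S)$, so it is Hausdorff too.

Now let $X$ be toral. Two different maps $A \map X$ differ on some toral scheme
$V \map A$. Their equalizer is a proper closed subscheme of the reduced scheme $V$,
so it misses a non-empty affine open set $W$. The two maps differ on every
non-empty scheme over $W$, so they do not agree densely.
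\end{proof}

\begin{remark}
\label{rem:sharp}
Reducedness cannot be dropped, because the gluing theorem \cite[Thm.~3.2.21]{MV}
implies that nilpotent thickenings of the base do not change $\cH(S)$. The stable
analogue of Theorem \ref{thm:base} is false even for reduced curves. By
localization and proper base change, a cuspidal cubic and its normalization have
equivalent stable motivic homotopy categories. The theorem shows that their
unstable categories are not equivalent.
\end{remark}

\section{Resolutions by sheaves of sets}

For the rest of the paper, $S$ is integral, normal and Noetherian, and we write
$\cH$ for $\cH(S)$. Each object of $\Sm_S$ is now a finite disjoint union of
integral schemes, so we describe sheaves by their values on connected (non-empty)
schemes. On such schemes, coproducts of sheaves are computed objectwise.

\begin{defn}
An $\A^1$-invariant sheaf of sets $Y$ is \dfn{taut} if $Y(U) \map Y(V)$ is injective
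for every \'etale map $V \map U$ of connected objects of $\Sm_S$. A subsheaf $A$ of
$Y$ is \dfn{closed} if all these maps take $Y(U) - A(U)$ into $Y(V) - A(V)$.
\end{defn}

Toral schemes are taut, and their smooth closed subschemes are closed subsheaves.
Limits, subsheaves and coproducts of taut sheaves are taut. Any global section of
a taut sheaf is a closed subsheaf, and finite unions and products of closed
subsheaves are closed.

\begin{lemma}
\label{lem:taut}
Let $Y \leftarrow A \map B$ be a diagram of taut sheaves with $A$ closed in $Y$.
Its pushout in $\cE(S)$ is computed objectwise on connected schemes, is taut, and is
also the pushout in $\cH$. The same holds for the union of a sequence of closed
inclusions of taut sheaves.
\end{lemma}

\begin{proof}
Restriction to the small Nisnevich site of any $U$ preserves colimits. On that
site, $Y$ is the coproduct of $A$ and a complementary subsheaf $A'$. So the pushout
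restricts to $B \amalg A'$. This gives the objectwise formula and the injectivity,
and the formula gives $\A^1$-invariance. A pushout of sheaves of sets along a
monomorphism is a pushout in $\Sh(S)$. Since it lies in $\cH$, it is a pushout
there. The argument for sequences is the same, using the successive complements.
\end{proof}

\begin{defn}
The \dfn{toral complexes} are the smallest class of taut sheaves that contains the
toral schemes and is closed under finite products, coproducts, pushouts along
closed inclusions, and unions of sequences of closed inclusions.
\end{defn}

A map $A \map B$ in an $\infty$-category is an \dfn{epimorphism} if
$\Map(B,Z) \map \Map(A,Z)$ is an inclusion of components for every $Z$.
Equivalently, $B \amalg_A B \map B$ is an equivalence. This is much stronger than
local surjectivity. Epimorphisms are stable under colimits and cobase change, and
they are preserved by colimit-preserving functors. A pushout along an epimorphism
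is also a pushout in the homotopy category.

\begin{thm}
\label{thm:KT}
For each motivic space $X$, one can choose a pushout square
\[
\xymatrix{
A_X \ar[r] \ar[d] & Y_X \ar[d] \\
B_X \ar[r] & X }
\]
in $\cH$ so that the following hold.
\begin{enumerate}[(a)]
\item The objects $A_X$, $B_X$ and $Y_X$ are toral complexes. In particular, they are
$\A^1$-invariant sheaves of sets.
\item The vertical maps are epimorphisms, and $\Sigma (Y_X)_+ \map \Sigma X_+$ is an
equivalence.
\item Every map $X \map X'$ in $\Ho(S)$ is covered by a map $Y_X \map Y_{X'}$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $K$ be a pointed motivic space with $\Sigma K$ contractible. For any pointed $Z$,
the component of the constant map in $\Map_*(K,Z)$ is contractible. Hence
$K \map *$ is an epimorphism. Since $\cH$ is cartesian closed, so is each projection
$W \times K \map W$. These projections also become equivalences after applying
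$\Sigma(-)_+$, because $\Sigma K_+ \simeq S^1 \vee \Sigma K$.

Lemma \ref{lem:interval} below provides a toral complex $I$ with disjoint global
sections $0$ and $1$ such that $\Sigma I$ is contractible. Take $0$ as the
basepoint. We use $I$ to build substitutes $K^n$ for the simplices, with face maps
but no degeneracies. Given $K^0, \ldots, K^{n-1}$, let $\partial K^n$ be the result
of gluing them according to the proper faces of $\Delta^n$, and put
$K^n = (\partial K^n)_+ \wedge I$. The section $1$ makes $\partial K^n$ a closed
subsheaf of $K^n$. By induction, $\partial K^n$ and $K^n$ are toral complexes. Each
$\Sigma K^n$ is contractible.

Represent $X$ by a simplicial presheaf on $\cR(S)$ that is cofibrant and fibrant
in the objectwise projective model structure. By \cite[Prop.~2.8]{D1}, it receives a
functorial objectwise weak equivalence from a simplicial presheaf whose terms are
coproducts of representables. After sheafifying and forgetting degeneracies, we
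have a semisimplicial object $X_\bullet$ whose terms are coproducts of toral schemes
and whose colimit in $\cH$ is $X$.

Let $Y_X$ be the coend of $X_\bullet \times K^\bullet$. It is built by attaching
$X_n \times K^n$ along $X_n \times \partial K^n$ for $n = 0, 1, \ldots$, so it is a
toral complex. By Lemma \ref{lem:taut}, it is also the coend in $\cH$. The maps
$K^m \map *$ therefore induce a map $Y_X \map X$, which is a colimit of projections
$X_n \times K^m \map X_n$. So it is an epimorphism and becomes an equivalence
after applying $\Sigma(-)_+$.

Put $A_X = \coprod_n X_n \times K^n$ and $B_X = \coprod_n X_n$. Applying
$\Map(-,Z)$ to the colimit just described, we see that $\Map(X,Z)$ consists of the
components of $\Map(Y_X,Z)$ whose restriction to each $X_n \times K^n$ factors
through $X_n$. This says that the square is a pushout. For (c), represent the given
map by a map of simplicial presheaves and use functoriality.
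\end{proof}

\begin{lemma}
\label{lem:interval}
There is a toral complex $I$ with two disjoint global sections such that $\Sigma I$
is contractible in $\cH$.
\end{lemma}

\begin{proof}
Let $x$ and $z$ be coordinates on $\A^2$. Let $V$ be the open set where $1 - xz$ is
invertible, and let $V'$ be the open set where $x$ is invertible. They cover $\A^2$,
and $(x, 1-xz)$ identifies $V \cap V'$ with $\Gm^2$. Form a toral complex $J$ from
$V \cap V'$ by collapsing the curve $z = 0$ to a point $0$ and the curve $z = 1$ to
another point $1$. Take $0$ as the basepoint. We claim that the resulting map
$S^0 \map J$ has null-homotopic suspension.

Let $Z$ be a pointed motivic space, and write $\pi(U) = \pi_1 Z(U)$. Suppose that $f$
in $\pi(V \cap V')$ restricts on the two curves to elements pulled back from $a$ and
$b$ in $\pi(S)$. We will show that $a = b$. The claim then follows by taking
$Z = \Sigma J$ and letting $f$ come from the unit $J \map \Omega\Sigma J$.

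The map $\pi_0 Z(\A^2) \map \pi_0 Z(V)$ is injective, since $V$ has a section over
$S$. So the Mayer--Vietoris sequence gives $f = f_1 f_2$, with $f_1$ in $\pi(V)$ and
$f_2$ in $\pi(V') = \pi(\Gm)$. The whole line $z = 0$ lies in $V$, so $f_1$ is
constant on it. Restricting $f = f_1f_2$ to the curve $z = 0$ now shows that $f_2$
is constant. Hence $f$ extends to an element $\tilde f$ of $\pi(V)$ whose value on
the line $z = 0$ is $a$. The line $x = 0$ also lies in $V$, so
$\tilde f(0,1) = a$.

The line $z = 1$ meets $V$ in $\A^1 - \{1\}$, and $\tilde f$ restricts to $b$ on
$\A^1 - \{0,1\}$. So it glues with the constant element $b$ on $\A^1 - \{0\}$ to
give an element of $\pi(\A^1)$. This element has the value $a$ at $0$ and $b$ at
$1$. Therefore $a = b$.

Let $I$ be the union of the closed inclusions
$J \map J \wedge J \map J \wedge J \wedge J \map \cdots$ obtained by smashing with
$S^0 \map J$. Each of them becomes null-homotopic after one suspension, so
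$\Sigma I$ is contractible.
\end{proof}

\section{Uniqueness of the model}

\begin{thm}
\label{thm:rigid}
Let $S$ be integral, normal and Noetherian, and let $\cC$ be a complete and
cocomplete $\infty$-category. Every equivalence of categories from $\Ho(S)$ to the
homotopy category of $\cC$ is naturally isomorphic to one induced by an equivalence
$\cH(S) \map \cC$.
\end{thm}

We use the given equivalence to identify the two homotopy categories. So $\cH$ and
$\cC$ have the same objects and the same homotopy classes of maps. They also have
the same products and coproducts, but a priori their pullbacks, pushouts and
mapping spaces are different. Equations between maps will always be equations in
the homotopy category.

\begin{proof}
Lemmas \ref{lem:discrete} and \ref{lem:colimits} below show that the taut sheaves
form a full subcategory of $\cC$, and that the inclusion preserves the colimits we
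have been using. Corollary \ref{cor:closed} shows that $\cC$ is cartesian closed.

Extend the inclusion $\cR(S) \map \cC$ to a colimit-preserving functor on
presheaves. It preserves finite products, since it does so on representables and
$\cC$ is cartesian closed. By the statement about \v{C}ech nerves in
Lemma \ref{lem:colimits}, and by Lemma \ref{lem:toral}(a), it factors through a
functor $F: \Sh(S) \map \cC$ that preserves colimits and finite products.

Let $M = F(\A^1)$. The schemes $\A^1 - \{0\}$ and $\A^1 - \{1\}$ are toral, so $F$
gives maps from them to $M$ that agree on the intersection. If we view $M$ as a
motivic space, these maps glue to an element of $\pi_0 M(\A^1) = \pi_0 M(S)$.
Hence the points $F(0)$ and $F(1)$ of $M$ are equal. But $M$ inherits a
multiplication from $\A^1$, for which $F(1)$ acts as the identity and $F(0)$ acts as
a constant map. So $M$ is terminal. Therefore $F$ factors through a functor
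$\cH \map \cC$, still called $F$, that preserves colimits and finite products.

For taut $Y$, there is a natural map $FY = \colim_{U \map Y} U \map Y$ in $\cC$, where
$U$ runs over toral schemes. It is an equivalence if $Y$ is toral. By
Lemmas \ref{lem:taut} and \ref{lem:colimits}, it is an equivalence for every toral
complex.

Now apply $F$ to the square of Theorem \ref{thm:KT}. The result is again a pushout
along an epimorphism. So $FX$ and $X$ are both pushouts of
$B_X \leftarrow A_X \map Y_X$ in the homotopy category. This gives an isomorphism
$FX \cong X$ under $Y_X$. It is natural because of Theorem \ref{thm:KT}(c) and
because $Y_X \map FX$ is an epimorphism. Thus $F$ induces the given equivalence of
homotopy categories.

Finally, $F$ preserves tensors with any space $K$. So the map
$\Map_\cH(X,X') \map \Map_\cC(FX,FX')$ is bijective on $[K,-]$ for all $K$, and $F$
is fully faithful.
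\end{proof}

\begin{cor}
\label{cor:rigid}
Let $S$ be integral, normal and Noetherian.
\begin{enumerate}[(a)]
\item Every self-equivalence of $\Ho(S)$ is uniquely isomorphic to $f^*$ for a unique
automorphism $f$ of $S$.
\item Suppose that $S$ has finite dimension. Any combinatorial model category whose
homotopy category is equivalent to $\Ho(S)$ is connected to the motivic flasque
model category by a zigzag of Quillen equivalences.
\end{enumerate}
\end{cor}

\begin{proof}
Theorems \ref{thm:rigid} and \ref{thm:base} give all of (a) except the uniqueness of
the natural isomorphism. An automorphism of the identity functor of $\Ho(S)$ is
trivial on toral schemes by Theorem \ref{thm:base}(a), and so it is trivial on
sheaves of sets. The epimorphisms $Y_X \map X$ show that it is trivial everywhere.

For (b), combinatorial model categories have presentable underlying
$\infty$-categories, and two of them are Quillen equivalent when these
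$\infty$-categories are equivalent \cite{D2} \cite[A.3.7.6--7]{L}.
\end{proof}

\subsection{Tensors with wedges of circles}

We still owe the three results used in the proof of Theorem \ref{thm:rigid}. The
difficulty is that $\cC$ might have more homotopies than $\cH$. We rule this out by
computing $A \otimes \Gamma$ for $\Gamma$ a wedge of circles, where $\otimes$ always
means the tensor in $\cC$.

For any space $K$, the presheaf with value $K$ on all connected schemes is a motivic
space, which we also call $K$. Excision holds because the sets of generic points in
an elementary square form a pushout along an injection. It follows that if a
discrete group $G$ acts on a motivic space $Z$, then the homotopy quotient $Z_{hG}$
formed in $\Sh(S)$ is again a motivic space. Indeed, for $U$ connected there is a
fiber sequence $Z(U) \map Z_{hG}(U) \map BG$. The map $j: Z \map Z_{hG}$ is a
$G$-torsor. So for maps $x, x': B \map Z$, we have
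\begin{equation}
\label{eq:torsor}
jx = jx' \quad\text{if and only if}\quad x' = kx \text{ for some } k: B \map G.
\end{equation}

\begin{prop}
\label{prop:circles}
Let $\Gamma$ be a wedge of any set of circles, and let $G = \pi_1\Gamma$. There is a
map $q: * \otimes \Gamma \map BG$ such that, for every object $A$, the map
$(\pr, q_A): A \otimes \Gamma \map A \times BG$ is an isomorphism. Here $q_A$ is the
composite of $q$ with $A \otimes \Gamma \map * \otimes \Gamma$.
\end{prop}

\begin{proof}
Let $g_i$ be the free generators of $G$, and let $\Lambda$ be the loop object of $BG$
in $\cC$. If $N$ is the fiber in $\cC$ of a map $E \map BG$, then the group
$[B,\Lambda]$ acts on the left on $[B,N]$. Two elements are in the same orbit exactly
when they have the same image in $[B,E]$.

For any motivic space $Z$, let $Z^G$ be the product of copies of $Z$ indexed by $G$,
with the action $(hx)_g = x_{gh}$. Put $Q = (S^1)^G$ and $E_0 = Q_{hG}$. Both are
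constant, connected and aspherical, and $G$ acts faithfully on the abelian group
$\pi_1 Q$. Thus we have:
\begin{quote}
$(*)$ Every map $B \times Q \map G$ factors through $B$. A map $k: B \map G$ is
determined by the map $B \times Q \map Q$ taking $(b,x)$ to $k(b)x$.
\end{quote}

\emph{Step 1. The fiber $N_0$ in $\cC$ of $E_0 \map BG$ is isomorphic to $Q$ over
$E_0$.} The map $E_0 \map BG$ has a section. So it induces a surjection from the
fundamental group of $\Map_\cC(B,E_0)$ at the constant map onto $[B,\Lambda]$. Hence
exactly one element of $[B,N_0]$ lies over the constant map. Take $B = U$ and
$B = U \times S^n$, with $U$ connected and toral. We find that the space $N_0(U)$ is
connected and that its homotopy groups inject into those of $E_0(U)$. Each of the
maps $N_0 \map E_0$ and $Q \map E_0$ factors through the other, since both become
null in $BG$. So they have the same image on fundamental groups, namely the normal
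subgroup $\pi_1 Q$. It follows that $N_0 \map Q$ is an isomorphism.

\emph{Step 2. The definition of $q$.} By Step 1, $\Lambda$ acts on $Q$ over $E_0$.
By \eqref{eq:torsor} and $(*)$, the action has the form
$\lambda \cdot x = \theta(\lambda)x$ for a map $\theta: \Lambda \map G$, and $\theta$
is a homomorphism. For $g$ in $G$, the self-maps $g$ and $\id$ of $Q$ have the same
image in $[Q,E_0]$. So $g = \omega \cdot \id$ for some $\omega$ in $[Q,\Lambda]$, and
$(*)$ gives $\theta(\omega) = g$. By restricting $\omega$ to a point, we see that
$[*,\Lambda] \map G$ is surjective. Choose $q_i$ in $[*,\Lambda]$ with
$\theta(q_i) = g_i$. These loops in $\Map_\cC(*,BG)$ define $q$.

\emph{Step 3. A comparison of fibers.} Let $Z$ be any motivic space. Put
$\widetilde E = (Z \times S^1)^G = Z^G \times Q$ and $E = \widetilde E_{hG}$. Let $N$
be the fiber in $\cC$ of the composite $c: E \map E_0 \map BG$. The diagram
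$E \map E_0 \leftarrow Q$ has pullback $\widetilde E$ in $\cH$ and pullback $N$ in
$\cC$. So there are maps $u: \widetilde E \map N$ and $v: N \map \widetilde E$ that
commute with the projections to $E$ and to $Q$. We claim that
\begin{equation}
\label{eq:shift}
v(\lambda \cdot ux) = \theta(\lambda)x
\end{equation}
as maps $\Lambda \times \widetilde E \map \widetilde E$. By \eqref{eq:torsor}, the
left side is $kx$ for some $k: \Lambda \times Z^G \times Q \map G$. Projecting to $Q$
and using $(*)$ gives $k = \theta$. In particular, $vu = \id$.

\emph{Step 4. Let $\varphi: A \otimes \Gamma \map E$ satisfy $c\varphi = q_A$. Then the
restriction of $\varphi$ to $A$ is $jz$ for a map $z: A \map \widetilde E$ that is
diagonal (all its $G$ coordinates are equal). Moreover, $\varphi$ is determined by this
restriction.}

Consider the fiber sequence
\[
\Map_\cC(A,N) \map \Map_\cC(A,E) \map \Map_\cC(A,BG).
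\]
We can represent $\varphi$ by a lift of the map $\Gamma \map \Map_\cC(A,BG)$ given by
the loops $q_i$. The basepoint of $\Gamma$ then gives an element $y$ of $[A,N]$ that
is fixed by each $q_i$. Put $z = vy$. Since $y$ and $uz$ have the same image in
$[A,E]$, we have $y = \lambda \cdot uz$ for some $\lambda$. Now \eqref{eq:shift}
gives $z = vy = \theta(\lambda)z$, and then
$z = v(q_i \cdot y) = g_i\theta(\lambda)z = g_iz$. So $z$ is fixed by $G$, which
means that it is diagonal.

A diagonal map is equivariant for the trivial action on $A$. So $z$ induces a map
$d: A \times BG \map E$ over $BG$. This gives a homotopy section of our fibration over
the component of the basepoint, and the section lands in the component of $jz$. We
obtain an exact sequence
\[
1 \map \pi_1(\Map_\cC(A,N), uz) \map \pi \map [A,\Lambda] \map 1,
\]
where $\pi = \pi_1(\Map_\cC(A,E), jz)$. The map $v$ is injective on the left-hand group
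because $v$ commutes with the projections to $E$. Since $vu = \id$, the map $u$
identifies that group with
\[
\pi_1(\Map_\cC(A,\widetilde E), z) = P^G.
\]
Here $P$ is the fundamental group of $\Map_\cC(A, Z \times S^1)$ at the common
coordinate of $z$.

Up to an inner automorphism of $P^G$, conjugation by a lift of $q_i$ to $\pi$ is the
monodromy of $q_i$ on the fiber. By \eqref{eq:shift}, this is the permutation $g_i$ of
the factors. So we can choose lifts that act by exactly these permutations. They
define a homomorphism $\tau: G \map \pi$ that lifts $g_i \mapsto q_i$. Any other lift
differs from $\tau$ by a $1$-cocycle of $G$ with values in $P^G$. Every such cocycle is
a coboundary, by the non-abelian Shapiro lemma. So all lifts are conjugate.

The map $\varphi$ corresponds to a conjugacy class of homomorphisms $G \map \pi$ whose
projections are conjugate to $g_i \mapsto q_i$. Since $\pi \map [A,\Lambda]$ is
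surjective, this class contains a lift. Therefore it is the class of $\tau$.

\emph{Step 5. Conclusion.} Let $Z$ be the fiber \emph{in $\cH$} of $q_A$, so that
$A \otimes \Gamma = Z_{hG}$. Let $p$ be the composite
$Z \map A \otimes \Gamma \map A$. It is the map on fibers over $BG$ induced by
$(\pr,q_A)$, so it suffices to show that $p$ is an isomorphism. The inclusion of $A$ in
$A \otimes \Gamma$ lifts to a map $s: A \map Z$, and $ps = \id$.

Let $a: Z \map (Z \times S^1)^G$ be the equivariant map $x \mapsto (gx, *)_g$. It
induces a map $\varphi: A \otimes \Gamma \map E$ with $c\varphi = q_A$, whose
restriction to $A$ is $jas$. By Step 4, $jas = jz$ for a diagonal map $z$. Diagonal
maps are fixed by every $k$, so \eqref{eq:torsor} gives $as = z$.

The map $d \circ (\pr,q_A)$ also lies over $q_A$ and restricts to $jz$. By Step 4, it
equals $\varphi$. Composing with $Z \map A \otimes \Gamma$ gives $ja = jzp$. As before,
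this implies that $a = zp = asp$. The coordinate of this equation at the identity of
$G$ says that $sp = \id$.
\end{proof}

\subsection{Colimits of taut sheaves}

We can now show that $\cC$ and $\cH$ treat taut sheaves in the same way.

\begin{lemma}
\label{lem:discrete}
Every taut sheaf $Y$ is $0$-truncated as an object of $\cC$.
\end{lemma}

\begin{proof}
For $U$ connected, let $W(U)$ be the free Boolean algebra on the set $Y(U)$. This
presheaf is $\A^1$-invariant, and its restriction maps along \'etale maps of
connected schemes are injective. We check that it is a sheaf. Each element of a free
Boolean algebra has a support, which is the smallest finite set of generators needed
to express it. Injections of generators preserve supports. Let $w_i$ be compatible
elements on a Nisnevich cover of $U$ by connected schemes $V_i$. The cover has a
section over a dense open set $U_0$, and this gives an element $w$ of $W(U_0)$ that
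agrees with $w_i$ on $V_i \times_U U_0$. So each member of the support of $w$ extends
over each $V_i$. The extensions are compatible because $Y$ is taut, so they glue.
Hence $w$ extends to an element of $W(U)$, and it restricts to the $w_i$.

The majority operation $m: W^3 \map W$ satisfies
$m(x,x,y) = m(x,y,x) = m(y,x,x) = x$. So $\Map_\cC(A,W)$ has an operation satisfying
these identities up to homotopy. Let $\alpha$ be an element of one of its homotopy
groups in positive degree. Then $m(\alpha,1,1)$ and $m(1,\alpha,1)$ are trivial. So is
their product $m(\alpha,\alpha,1)$, which is freely homotopic to $\alpha$. Thus $W$
is $0$-truncated in $\cC$.

Finally, $Y \map W$ is a monomorphism in the homotopy category. So for $n \geq 1$, any
map $A \otimes S^n \map Y$ is determined by its restriction to $A$.
\end{proof}

It follows that the ordinary category of taut sheaves is a full subcategory of $\cC$.
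It also follows that for taut $X$, the homotopy categories of $\cC_{/X}$ and
$\cH_{/X}$ are both equal to the ordinary slice $\Ho(S)_{/X}$. In particular, fiber
products over $X$ are the same in $\cC$ and in $\cH$.

\begin{cor}
\label{cor:closed}
If $X$ is taut, then $\cC_{/X}$ is cartesian closed. In particular, $\cC$ is cartesian
closed.
\end{cor}

\begin{proof}
Let $A$, $B$ and $Z$ be objects over $X$. By Proposition \ref{prop:circles}, the natural
map
\[
(A \times_X B) \otimes K \map A \times_X (B \otimes K)
\]
is an isomorphism when $K$ is a wedge of circles, since both sides are compatibly
identified with $A \times_X B \times BG$. By iterating, the same holds when $K$ is a
finite product of such wedges.

Let $Z^A$ be the exponential in $\cH_{/X}$. Its evaluation map induces a map
\[
e: \Map_{\cC_{/X}}(B, Z^A) \map \Map_{\cC_{/X}}(A \times_X B, Z)
\]
that is bijective on $\pi_0$ for all $B$. By the previous paragraph, $e$ is bijective on
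$[K,-]$ for every finite product $K$ of wedges of circles.

Any map of spaces with this property is an equivalence. Taking $K = S^1$ shows that it is
injective on fundamental groups. It is surjective on them because a large wedge of
circles can be mapped onto a whole fundamental group of the target, and this map lifts
up to conjugacy. The property is inherited by free loop spaces, so the higher homotopy
groups follow by induction. Thus $Z^A$ is an exponential in $\cC_{/X}$.
\end{proof}

\begin{lemma}
\label{lem:colimits}
The inclusion of the taut sheaves in $\cC$ preserves coproducts, pushouts along closed
inclusions, and unions of sequences of closed inclusions. It takes the augmented
\v{C}ech nerve of any locally surjective map to a colimit diagram.
\end{lemma}

\begin{proof}
Coproducts are detected in the homotopy category. In each remaining case we have a
cocone of taut sheaves with vertex $X$. We must show that the map to $X$ from the
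colimit in $\cC$ is an isomorphism. If we regard it as a map of motivic spaces, we can
check this after pulling back along each member of a jointly epimorphic family of
taut sheaves $X_i \map X$. By Corollary \ref{cor:closed}, these pullbacks preserve
colimits in $\cC$. So it suffices to treat the pulled back cocones.

The \v{C}ech nerve of $Y \map X$ becomes split after pulling back to $Y$. A sequence of
subsheaves becomes eventually constant after pulling back to one of its terms. If
$X$ is the union of two subsheaves, then the square formed with their intersection
has two parallel isomorphisms after pulling back to either one. So all of these are
colimit diagrams in $\cC$.

Now let $X = B \amalg_A Y$, where $A$ is closed in $Y$. After pulling back to $B$, the
square has two parallel isomorphisms. After pulling back to $Y$, it becomes the
right-hand square of
\[
\xymatrix{
A \ar[r] \ar[d] & A \times_B A \ar[r] \ar[d] & A \ar[d] \\
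Y \ar[r] & Y \times_X Y \ar[r] & Y. }
\]
The left-hand square, whose horizontal maps are diagonals, expresses $Y \times_X Y$ as
the union of two subsheaves with intersection $A$. So it is a pushout in $\cC$. The
horizontal composites are identities, so the right-hand square is a pushout as well.
\end{proof}

\begin{thebibliography}{SGA4}

\bibitem[BSP]{BSP} C.~Barwick and C.~Schommer-Pries, \emph{On the unicity of the theory
of higher categories}, J. Amer. Math. Soc. \textbf{34} (2021).

\bibitem[Br]{Br} M.~Brandenburg, \emph{Rosenberg's reconstruction theorem},
Expo. Math. \textbf{36} (2018).

\bibitem[CHW]{CHW} M.~Carlson, P.~J. Haine and S.~Wolf, \emph{Reconstruction of schemes
from their \'etale topoi}, arXiv:2407.19920.

\bibitem[vD]{vD} R.~van Dobben de Bruyn, \emph{Automorphisms of categories of schemes},
arXiv:1906.00921.

\bibitem[D1]{D1} D.~Dugger, \emph{Universal homotopy theories}, Adv. Math.
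\textbf{164} (2001).

\bibitem[D2]{D2} D.~Dugger, \emph{Combinatorial model categories have presentations},
Adv. Math. \textbf{164} (2001).

\bibitem[H1]{H1} M.~Hoyois, \emph{A quadratic refinement of the
Grothendieck--Lefschetz--Verdier trace formula}, Algebr. Geom. Topol. \textbf{14} (2014).

\bibitem[H2]{H2} M.~Hoyois, \emph{The six operations in equivariant motivic homotopy
theory}, Adv. Math. \textbf{305} (2017).

\bibitem[H3]{H3} M.~Hoyois, \emph{The Steinberg relation}, note available on the
author's web page.

\bibitem[HK]{HK} P.~Hu and I.~Kriz, \emph{The Steinberg relation in $\A^1$-stable
homotopy}, Internat. Math. Res. Notices (2001).

\bibitem[I]{I} D.~C. Isaksen, \emph{Flasque model structures for simplicial presheaves},
K-Theory \textbf{36} (2005).

\bibitem[KT]{KT} D.~M. Kan and W.~P. Thurston, \emph{Every connected space has the
homology of a $K(\pi,1)$}, Topology \textbf{15} (1976).

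\bibitem[K]{K} A.~Kock, \emph{Synthetic differential geometry}, Cambridge University
Press, 1981.

\bibitem[L]{L} J.~Lurie, \emph{Higher topos theory}, Ann. of Math. Stud. 170,
Princeton University Press, 2009.

\bibitem[MMS]{MMS} T.~Matumoto, N.~Minami and M.~Sugawara, \emph{On the set of free
homotopy classes and Brown's construction}, Hiroshima Math. J. \textbf{14} (1984).

\bibitem[Ma]{Ma} C.~R.~F. Maunder, \emph{A short proof of a theorem of Kan and Thurston},
Bull. London Math. Soc. \textbf{13} (1981).

\bibitem[Mo]{Mo} S.~Mochizuki, \emph{Categorical representation of locally noetherian
log schemes}, Adv. Math. \textbf{188} (2004).

\bibitem[MV]{MV} F.~Morel and V.~Voevodsky, \emph{$\A^1$-homotopy theory of schemes},
Publ. Math. IH\'ES \textbf{90} (1999).

\bibitem[P]{P} G.~M.~L. Powell, \emph{Zariski excision and the Steinberg relation},
preprint, 2002.

\bibitem[RS]{RS} G.~Raptis and F.~Strunk, \emph{Model topoi and motivic homotopy theory},
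arXiv:1704.08467.

\bibitem[S]{S} S.~Schwede, \emph{The stable homotopy category is rigid}, Ann. of Math.
\textbf{166} (2007), 837--863.

\bibitem[SGA4]{SGA4} M.~Artin, A.~Grothendieck and J.-L. Verdier, \emph{Th\'eorie des
topos et cohomologie \'etale des sch\'emas, Tome 1}, Lecture Notes in Math. 269,
Springer, 1972.

\bibitem[Ta]{Ta} W.~Taylor, \emph{Varieties obeying homotopy laws}, Canad. J. Math.
\textbf{29} (1977).

\bibitem[To]{To} B.~To\"en, \emph{Vers une axiomatisation de la th\'eorie des
cat\'egories sup\'erieures}, K-Theory \textbf{34} (2005).

\bibitem[V]{V} V.~Voevodsky, \emph{\'Etale topologies of schemes over fields of finite
type over $\mathbb Q$}, Math. USSR-Izv. \textbf{37} (1991).

\bibitem[Y]{Y} T.~Yuji, \emph{Category-theoretic reconstruction of schemes from
categories of reduced schemes}, arXiv:2203.04447.

\end{thebibliography}

\end{document}
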